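\documentclass[10pt, a4paper, reqno]{amsart}

\usepackage{amssymb, amsmath, amsthm, mathtools}
\usepackage[colorlinks=true, linkcolor=blue, citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcounter{claim}[theorem]
\renewcommand{\theclaim}{\arabic{claim}}
\newenvironment{claim}{\par\medskip\refstepcounter{claim}\noindent\textbf{Claim \theclaim.}}{\par}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Bir}{Bir}
\DeclareMathOperator{\Der}{Der}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\ord}{ord}
\newcommand{\OO}{\mathcal{O}}
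\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\renewcommand{\AA}{\mathbb{A}}
\newcommand{\BB}{\mathbf{B}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\fv}{\mathfrak{v}}
\newcommand{\fw}{\mathfrak{w}}

\title{The Lie Algebra of the Cremona Group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\setcounter{tocdepth}{1}

\begin{abstract}
We show that a rational vector field on the complex projective plane is tangent to a family of Cremona transformations if and only if each component of its polar curve is Cremona equivalent to a line. This solves a problem posed by Mumford in 1974. In every dimension $n \geq 2$, the Lie algebra of the Cremona group turns out to be the algebra of derivations of a principal ideal domain. It is simple, and its automorphism group is the Cremona group. We also describe the Lie algebra of $\Bir(X)$ for every conic bundle $X$. The main geometric step holds for all uniruled varieties: a vector field tangent to a family of birational transformations has poles only along uniruled divisors of negative log Kodaira dimension.
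\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Let $X$ be an irreducible complex variety. Following Demazure \cite{Dem70}, one studies the group $\Bir(X)$ by means of its algebraic families. In 1974, Mumford proposed the following for the plane Cremona group $G$ \cite{Mum76}:
\begin{quote}
``The problem is to topologize $G$ and associate to it a Lie algebra consisting, roughly, of those meromorphic vector fields $D$ on $\PP^2(\CC)$ which `integrate' into an analytic family of Cremona transformations.''
\end{quote}
The first half of this problem is now well understood. Blanc and Furter \cite{BF13} described the families and the topology of $\Bir(\PP^n)$, and Regeta, Urech and van Santen \cite{RUvS} did so for arbitrary $X$. This article solves the second half.

Two natural candidates for the Lie algebra fail. The Lie algebra of Demazure's group functor consists of all rational vector fields, and we will see that most of them are tangent to no family. The vector fields whose own flow is birational, studied by Cerveau--D\'eserti \cite{CD13} and Mar\'in--Nicolau \cite{MN25}, do not form a vector space. For $\Aut(\AA^n)$ the answer is classical: one gets the polynomial vector fields of constant divergence, see \cite[\S15.7]{FK18}. For birational transformations, the condition concerns only the position of the poles.

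We call a rational vector field $\xi$ on $X$ a \emph{velocity} if there is an algebraic family of birational transformations, parametrized by a smooth curve, with an expansion
\[
g_t = \id + t^m \xi + (\textrm{terms of higher order in $t$}), \qquad m \geq 1 .
\]
The velocities form a Lie algebra $\fg(X)$, see Section~\ref{Sec.Prel}. We say that a divisor is \emph{polar} if some velocity has a pole along it. Our answer to Mumford's problem reads as follows.

\begin{theorem}[Section~\ref{Sec.Cremona}]\label{Thm.Plane}
For a rational vector field $\xi$ on $\PP^2$, the following are equivalent:
\begin{enumerate}
\item\label{P1} $\xi = \frac{d}{dt} g_t |_{t=0}$ for an analytic family $(g_t)$ of Cremona transformations with $g_0 = \id$;
\item\label{P2} $\xi \in \fg(\PP^2)$;
\item\label{P3} every irreducible curve in $\PP^2$ along which $\xi$ has a pole is Cremona equivalent to a line;
\item\label{P4} $\xi$ is a finite sum of conjugates of $\partial/\partial y$ under $\Bir(\PP^2)$.
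\end{enumerate}
The family in \eqref{P1} can then be chosen algebraic and parametrized by $\AA^1$.
\end{theorem}

For example, if $h \in \CC[x,y]$ is irreducible of degree at most five, then $h^{-1}\partial/\partial y$ is tangent to a family exactly when the curve $h = 0$ is rational. For a rational sextic with ten nodes, it is tangent to no family. In arbitrary dimension we obtain:

\begin{theorem}[Proposition~\ref{Prop.Pn}, Theorem~\ref{Thm.Iso}]\label{Thm.Pn}
Let $n \geq 2$. A rational vector field lies in $\fg(\PP^n)$ if and only if each component of its divisor of poles is a component of a limit of Cremona contractible hypersurfaces. Inverting in $\CC[x_1, \ldots, x_n]$ the equations of all components of such limits gives a principal ideal domain $R_n$ with $\fg(\PP^n) = \Der(R_n)$. This Lie algebra is simple, and $\Aut(\fg(\PP^n)) = \Bir(\PP^n)$.
\end{theorem}

The hardest part is to show that certain divisors are not polar. For a prime divisor $D$, let $\kappa(X,D)$ be the Iitaka dimension of $K_X + D$ on a smooth projective model on which $D$ is smooth.

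\begin{theorem}[Propositions~\ref{Prop.Uniruled}, \ref{Prop.Kodaira}]\label{Thm.Poles}
Every polar divisor $D$ is uniruled. If $X$ is uniruled, then moreover $\kappa(X,D) = -\infty$.
\end{theorem}

A polar divisor may occur with multiplicity in a limit of contracted divisors, so the usual semicontinuity of log plurigenera does not apply. Instead, we move from a polarization to its pull-back along a path of classes on which the volume decreases in the direction of the canonical class. We then examine the first point of this path at which $D$ enters the augmented base locus.

The description by poles extends to every variety that is birational to a conic bundle, and thus to every ruled variety. A \emph{conic structure} on $X$ is a subfield $\CC \subseteq F \subseteq \CC(X)$ over which $\CC(X)$ is the function field of a smooth conic $Q_F$.

\begin{theorem}[Section~\ref{Sec.Conic}]\label{Thm.Conic}
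Assume that $X$ has a conic structure. Let $K_0$ be the intersection of all conic structures, and let $\fs(X)$ consist of the velocities that annihilate $K_0$. Then $\fs(X)$ is simple, and it is the smallest non-zero ideal of $\fg(X)$. Moreover:
\begin{enumerate}
\item\label{C1} If there is only one conic structure $F$, then $\fs(X) = H^0(Q_F, T_{Q_F/F})$, which is a form of $\mathfrak{sl}_2$ over $F$.
\item\label{C2} Otherwise, the rational functions with poles only along polar divisors form a Dedekind domain $R_X$ with fraction field $\CC(X)$, and $\fs(X) = \Der_{K_0}(R_X)$.
\end{enumerate}
\end{theorem}

Together with a theorem of Skryabin, this gives:

\begin{theorem}[Section~\ref{Sec.Iso}]\label{Thm.Iso}
If $X$ and $X'$ have conic structures, then every isomorphism of complex Lie algebras $\fg(X) \to \fg(X')$ is induced by a unique birational map $X \dashrightarrow X'$.
\end{theorem}

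The abstract group $\Bir(X)$ also determines $X$ when $X$ is rational \cite{RUvS2} or ruled \cite{CERUvS}. However, its isomorphisms need not come from birational maps and field automorphisms, even for $X = \PP^3$ \cite{Zik23}. For the Lie algebra of all rational vector fields on $\PP^n$, the automorphisms were computed in \cite{Bav13}.

\subsection*{A numerical criterion in higher dimensions?}
For $\PP^2$, the necessary conditions of Theorem~\ref{Thm.Poles} are sufficient. For $\PP^n$ with $n \geq 3$ we do not know whether this is so, and the criterion of Theorem~\ref{Thm.Pn} is not effective. One cannot drop the limits from it, since a smooth cubic threefold in $\PP^4$ is polar without being contractible (Example~\ref{Exa.Cubic}).

\section{Preliminaries}\label{Sec.Prel}

We work over $\CC$. The results therefore also hold over the algebraic closure of the function field of a complex curve, as this field is isomorphic to $\CC$. Throughout, $X$ is an irreducible variety of dimension $n \geq 2$ and $K = \CC(X)$. A \emph{vector field} is an element of $\Der(K) = \Der_\CC(K)$. A \emph{divisor over $X$} is a prime divisor $D$ on a normal birational model, identified with its valuation ring $\OO_D$. A vector field has a \emph{pole} along $D$ if it does not preserve $\OO_D$.

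As in \cite{RUvS}, an \emph{algebraic family} parametrized by a variety $T$ is a birational self-map $\theta$ of $T \times X$ over $T$ that is a local isomorphism at some point of each fibre. An \emph{arc} is an algebraic family, parametrized by a pointed smooth curve $(T,0)$, whose member at $0$ is the identity. If $t$ is a local parameter at $0$, then the local ring of $T \times X$ along $\{0\} \times X$ has completion $K[[t]]$. Up to shrinking $T$, an arc is the same as a $\CC(T)$-automorphism $\theta^*$ of $\CC(T \times X)$ with $\theta^* f \in f + tK[[t]]$ for all $f \in K$.

\begin{definition}
We denote by $\fg(X)$ the set of $\xi \in \Der(K)$ for which there are an arc $\theta$, a local parameter $t$ and $m \geq 1$ with
\begin{equation}\label{Eq.Velocity}
\theta^* f \equiv f + t^m \xi(f) \pmod{t^{m+1}} \qquad \textrm{for all $f \in K$} .
\end{equation}
We call $\xi$ a \emph{velocity} of $\theta$. A divisor over $X$ is \emph{polar} if it is a pole of a velocity.
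\end{definition}

It suffices to check \eqref{Eq.Velocity} on generators of $K$. Both $\fg(X)$ and the set of polar divisors are birational invariants, and they are stable under $\Bir(X)$. Suppose that $X$ is smooth, that $D \subset X$, and that $\theta$ is defined at the generic point of $\{0\} \times D$. Then $\theta^*(\OO_D) \subseteq \OO_D[[t]]$, so the velocities of $\theta$ have no pole along $D$.

\begin{proposition}\label{Prop.Lie}
The set $\fg(X)$ is a Lie subalgebra of $\Der(K)$.
\end{proposition}

\begin{proof}
Rescaling $t$ rescales $\xi$. For $i = 1,2$, let $(\theta_i, t_i, m_i, \xi_i)$ satisfy \eqref{Eq.Velocity}. After the base changes $t_1 = t^{m_2}$ and $t_2 = t^{m_1}$, both arcs have the same curve, parameter and exponent $m$. Then $\theta_1^*\theta_2^* = \id + t^m(\xi_1 + \xi_2) + \cdots$, and the commutator of $\theta_1^*$ and $\theta_2^*$ equals $\id + t^{2m}[\xi_1, \xi_2] + \cdots$.
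\end{proof}

\begin{lemma}\label{Lem.Equations}
Let $E$ be a $\Bir(X)$-stable subspace of $K$ or of $\Der(K)$ that is defined by linear differential equations with coefficients in $K$. Then $E$ is $\fg(X)$-stable.
\end{lemma}

\begin{proof}
The transform of $e \in E$ by an arc satisfies the equations on a general fibre of $T \times X \to T$, hence identically. So do its Taylor coefficients in $t$. The coefficient of $t^m$ is $\xi(e)$, respectively $[\xi, e]$.
\end{proof}

The next lemma says that a limit of velocities is a velocity.

\begin{lemma}\label{Lem.Limit}
Let $(T,0)$ be a pointed smooth curve and let $L$ be an algebraic closure of $\CC(T)$. Let $\eta = \eta_0 + t\eta_1 + \cdots$ be a $\CC(T)$-derivation of $\CC(T \times X)$. If $\eta \in \fg(X_L)$, then $\eta_0 \in \fg(X)$.
\end{lemma}

\begin{proof}
After a finite base change, an arc $\Theta$ with velocity $\eta$ is defined over $\CC(T)$. Its parameter curve is the generic fibre of a smooth projective surface $\Sigma \to T$, and its base point is a section $\sigma$. If $s$ is an equation of $\sigma$ near $\sigma(0)$, then $t,s$ are local coordinates there. For $f$ in a finite set of generators of $K$ we have
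\[
\Theta^* f = f + s^m u_f(t,s), \qquad u_f(t,0) = \lambda \eta(f),
\]
where $\lambda = ct^e + \cdots \in \CC(T)$ with $c \neq 0$ is independent of $f$. Here $u_f$ is a quotient of elements of $K[[t,s]]$ whose denominator is not divisible by $s$. Hence $u_f(t,t^N)$ tends to $u_f(t,0)$ in $K((t))$ as $N \to \infty$. For large $N$, the map $\Theta$ restricts to a birational map over the curve $s = t^N$, and this restriction sends $f$ to $f + c\,t^{Nm+e}\eta_0(f) + \cdots$.
\end{proof}

\section{The poles of a velocity}\label{Sec.Poles}

This section contains the proof of Theorem~\ref{Thm.Poles}. The first assertion is elementary.

\begin{proposition}\label{Prop.Uniruled}
Every polar divisor $D$ is uniruled.
\end{proposition}

\begin{proof}
We may assume that $X$ is smooth and projective and contains $D$. We identify $X$ with $\{0\} \times X$. Let $\theta$ be an arc whose velocity $\xi$ has a pole along $D$. As $\theta^{-1}$ has velocity $-\xi$, it is undefined along $D$. Choose a composition $q \colon \Gamma \to T \times X$ of blow-ups with smooth centres such that $p = \theta^{-1} \circ q$ is a morphism.

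For $z \in D$, the set $p(q^{-1}(z)) \subseteq X$ is rationally chain connected and contains $z$. It has positive dimension by Zariski's main theorem. It avoids the dense open set $U \subseteq X$ of points at which $\theta$ is a local isomorphism, because $\theta$ fixes these points. Thus $X \setminus U$ contains a rational curve through $z$. For general $z$, the only component of $X \setminus U$ through $z$ is $D$.
\end{proof}

For the second assertion we recall four results on a smooth projective variety $W$. We write $\BB_+$ and $\BB_-$ for the augmented and the restricted base locus. For a subvariety $Z$ of dimension $d \geq 1$, we write $h^0(W|Z, N)$ for the rank of $H^0(W,N) \to H^0(Z,N|_Z)$, and $\vol_{W|Z}(N) = \limsup d!\, h^0(W|Z, mN)/m^d$.

\begin{enumerate}
\item[(V1)] The volume is of class $C^1$ on the big cone \cite[Theorem~A]{BFJ09}.
\item[(V2)] The asymptotic order of vanishing $\ord_Z\|\cdot\|$ is convex on the big cone, and it is positive exactly at the classes $\alpha$ with $Z \subseteq \BB_-(\alpha)$ \cite[Theorems~A and~B]{ELMNP06}.
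\item[(V3)] On the open convex cone where $Z \not\subseteq \BB_+$, the upper limit above is a limit, and $\vol_{W|Z}^{1/d}$ is a positive, continuous and concave function. If $Z$ is an irreducible component of $\BB_+(\beta)$ for a real class $\beta$, then $\vol_{W|Z}(N) \to 0$ as the class of the $\QQ$-divisor $N$ tends to $\beta$ \cite[Theorems~A and~5.7]{ELMNP09}.
\item[(V4)] Let $S \subset W$ be a smooth prime divisor, and let $M$ be a nef and big divisor with $S \not\subseteq \BB_+(M)$. If $j \geq 1$ and $j(K_W + S) + M$ is pseudo-effective, then
\[
H^0(W, j(K_W + S) + M) \to H^0(S, jK_S + M|_S)
\]
is surjective \cite[Theorem~A with $\Delta = 0$]{EP12}.
\end{enumerate}

\begin{proposition}\label{Prop.Kodaira}
If $X$ is uniruled and $D$ is polar, then $\kappa(X,D) = -\infty$.
\end{proposition}

\begin{proof}
By \cite[Corollary~1.3.3]{BCHM}, $X$ is birational to a Mori fibre space $X'$. Adding a large multiple of an ample class of the base to an ample class of $X'$ gives an ample class $A'$ with $K_{X'} \cdot (A')^{n-1} < 0$. We pull $A'$ back to a resolution and perturb it. So we may assume that $X$ is smooth and projective, that $D \subset X$ is smooth, and that $X$ has a projectively normal embedding whose hyperplane class $A$ satisfies
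\[
K_X \cdot A^{n-1} < 0 .
\]
Suppose that $0 \neq \omega \in H^0(X, r(K_X + D))$ for some $r \geq 1$.

Let $\theta$ be an arc whose velocity has a pole along $D$, and complete $T$ to a smooth projective curve. Then $\pr_X \circ \theta$ is undefined along $Z = \{0\} \times D$. The closure of its base scheme on the generic fibre does not contain $Z$, for reasons of dimension. Blowing up this closure and resolving, we get a birational morphism $\pi \colon W \to T \times X$ such that:
\begin{itemize}
\item $W$ is smooth and projective, and so is the strict transform $S$ of $\{0\} \times X$;
\item $\pi$ is an isomorphism over the generic point of $Z$;
\item $p = \pr_X \circ \pi$ and $q = \pr_X \circ \theta \circ \pi$ induce birational morphisms from the generic fibre $Y$ of $W \to T$ to $X_{\CC(T)}$.
\end{itemize}
We write $Z$ also for its strict transform, which has codimension two in $W$. Let $V$ be the sum of one fibre over a point $\neq 0$ and of the components $\neq S$ of the fibre over $0$. Then $Z \not\subseteq V$, and for every divisor $N$ on $W$ we have:
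\begin{quote}
$(\ast)$ A section of $N|_Y$ without pole along $S$ becomes a global section of $N + cV$ for $c \gg 0$, after multiplication by a suitable unit of $\OO_{T,0}$.
\end{quote}
The sections of $N|_Y$ without pole along $S$ form a free $\OO_{T,0}$-module of rank $h^0(Y,N)$. Indeed, after clearing one denominator they lie in $\OO_{T,0} \otimes E$ for a finite-dimensional subspace $E \subset K$. Hence their restrictions to $S$ form a space of dimension $h^0(Y,N)$.

For $\alpha \in N^1(W)_\RR$ put $\varphi(\alpha) = \vol(\alpha|_Y)$. This function factors through the image $N_Y$ of $N^1(W)_\RR$ in the N\'eron--Severi space of the geometric generic fibre. Let $P \subset N_Y$ be the cone of pseudo-effective classes. Let $\Lambda$ be the open convex set of linear forms on $N_Y$ that are positive on $P \setminus \{0\}$ and negative on $K_Y$. By (V1), the set
\[
\mathcal{U} = \{ \alpha \in N^1(W)_\RR \mid \textrm{$\alpha|_Y$ is big and $d\varphi_\alpha \in \Lambda$} \}
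\]
is open. Fix an ample class $H$ on $W$. For small $\tau > 0$ put
\[
\alpha_0 = p^*A + \tau H, \qquad \alpha_1 = q^*A + \tau H .
\]
The first claim rests on the correspondence between movable curves and movable divisors, as in \cite{LX19}.

\begin{claim}\label{Claim.Path}
The classes $\alpha_0$ and $\alpha_1$ are joined by a path in $\mathcal{U}$.
\end{claim}

\begin{proof}
Each $\alpha_i|_Y$ is ample, so $d\varphi_{\alpha_i}$ is the intersection with $n(\alpha_i|_Y)^{n-1}$. Its value on $K_Y$ tends to $nK_X \cdot A^{n-1} < 0$ as $\tau \to 0$. Thus $\alpha_i \in \mathcal{U}$.

For $\lambda \in \Lambda$, let $M_\lambda$ be the set where $\varphi$ attains its maximum on the compact slice $P \cap \{\lambda = 1\}$. Since $\varphi^{1/n}$ is concave, $M_\lambda$ is non-empty and convex, and it consists of the big classes of the slice at which $d\varphi$ is a positive multiple of $\lambda$. The projection $\{(\lambda, w) \mid w \in M_\lambda\} \to \Lambda$ is proper and surjective with connected fibres. Hence $\bigcup_\lambda M_\lambda$ is connected. The open set $\mathcal{U}$ is the preimage of the cone over this union, so it is connected.
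\end{proof}

\begin{claim}\label{Claim.Loci}
If $\tau$ is small enough, the following holds.
\begin{enumerate}
\item\label{L1} For every compact $\Omega \subset \mathcal{U}$ and all $c \gg 0$, no prime divisor through $Z$ lies in $\BB_+(\alpha + cV)$ for any $\alpha \in \Omega$.
\item\label{L2} For all $c \geq 0$ we have $Z \not\subseteq \BB_+(\alpha_0 + cV)$ and $Z \subseteq \BB_+(\alpha_1 + cV)$.
\end{enumerate}
\end{claim}

\begin{proof}
\eqref{L1}: Given $\alpha \in \mathcal{U}$, choose a $\QQ$-divisor $N$ with class in $\mathcal{U}$ and an ample $\QQ$-divisor $H'$ such that $\alpha - N - H'$ is ample. Let $E$ be a prime divisor that dominates $T$. Since $d\varphi_N(E) > 0$, subtracting any small multiple of $E$ lowers the volume of $N|_Y$. So $N|_Y$ has asymptotic order zero along $E$. By (V2), $E|_Y$ is not in the stable base locus of $(N + H')|_Y$. By $(\ast)$, for $c \gg 0$ the stable base locus of $N + H' + cV$ contains neither $S$ nor a divisor that dominates $T$. No other prime divisor passes through $Z$. This base locus contains $\BB_+(\alpha' + cV)$ for all $\alpha'$ near $\alpha$, and we conclude by compactness.

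\eqref{L2}: The first assertion holds because $\alpha_0$ is ample. For the second, consider
\[
\nu(\alpha) = \lim_{c \to \infty} \ord_Z\|\alpha + cV\|
\]
on the open cone where $\alpha|_Y$ is big. By $(\ast)$ and (V2), this is a decreasing limit of convex functions. So $\nu$ is convex, hence continuous, and it suffices to show that $\nu(q^*A) \geq 1$.

Write $q = (g_0 : \cdots : g_l)$ with coprime $g_i \in \OO_{W,Z}$. As $q$ is undefined along $Z$, all $g_i$ lie in the maximal ideal $\mathfrak{m}$. Let $G \in |m(q^*A + cV)|$. By projective normality, $G|_Y$ is the pull-back under $q$ of the zero set of a form $h$ of degree $m$ with coefficients in $\OO_{T,0}$ whose reduction does not vanish on $X$. The function $h(g_0, \ldots, g_l)$ lies in $\mathfrak{m}^m$. It does not vanish on $S$, since $q|_S$ is birational. Its divisor is thus contained in $G$ near the generic point of $Z$, and $\ord_Z(G) \geq m$.
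\end{proof}

We fix such a $\tau$, a path $\gamma$ as in Claim~\ref{Claim.Path}, and a compact neighbourhood $\Omega \subset \mathcal{U}$ of its image. Put $\Xi = K_W + S$ and $\varphi_c(\alpha) = \vol_{W|S}(\alpha + cV)$.

\begin{claim}\label{Claim.Slope}
There is $\delta > 0$ such that for all $c \gg 0$, all $\alpha \in \Omega$ and all small $\varepsilon > 0$,
\[
\varphi_c(\alpha) - \varphi_c(\alpha + \varepsilon \Xi) \geq \delta \varepsilon .
\]
\end{claim}

\begin{proof}
Let $\alpha \in \mathcal{U}$ be the class of a $\QQ$-divisor. The linear series on $S$ restricted from the multiples of $\alpha + cV$ increase with $c$. By $(\ast)$, their union has dimension $h^0(Y, m\alpha)$ in degree $m$. For large $c$ they contain an ample series, as $S \not\subseteq \BB_+(\alpha + cV)$. The Okounkov body of the union is the closure of the union of their Okounkov bodies, and it is bounded because its volume is finite. Hence $\varphi_c(\alpha) \to \varphi(\alpha)$ by \cite[Proposition~2.1, Theorem~2.13]{LM09}. The functions $\psi_c = \varphi_c^{1/n}$ are concave by (V3), so they converge to $\psi = \varphi^{1/n}$ uniformly on compact subsets of $\mathcal{U}$.

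We have $d\varphi(\Xi) = d\varphi(K_Y) < 0$ on $\mathcal{U}$. Thus there are $\varepsilon_0, \delta_0 > 0$ such that $\psi_c(\alpha - \varepsilon_0\Xi) - \psi_c(\alpha) \geq \delta_0$ on $\Omega$ for all $c \gg 0$. Concavity gives
\[
\psi_c(\alpha) - \psi_c(\alpha + \varepsilon\Xi) \geq \varepsilon\delta_0/\varepsilon_0 .
\]
The claim follows, since $\psi_c$ is bounded away from zero on $\Omega$.
\end{proof}

From now on we fix one large $c$. By Claim~\ref{Claim.Loci}\eqref{L2}, there is a first class $\beta$ on the path $\gamma + cV$ with $Z \subseteq \BB_+(\beta)$, and it is not the starting point. By Claim~\ref{Claim.Loci}\eqref{L1}, $Z$ is an irreducible component of $\BB_+(\beta)$.

Choose prime divisors $G_1, \ldots, G_k$ that do not contain $Z$ and whose classes span $N^1(W)_\RR$. There are $\QQ$-divisors $N$ supported on the $G_i$, with class arbitrarily close to $\beta$, such that $Z \not\subseteq \BB_+(N)$.

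\begin{claim}\label{Claim.Count}
There is a divisor $B$ such that for all such $N$ close to $\beta$ and all small rational $\varepsilon > 0$,
\[
\vol_{W|S}(N) - \vol_{W|S}(N + \varepsilon\Xi) \leq n\varepsilon \vol_{W|Z}(N + \varepsilon B) .
\]
\end{claim}

\begin{proof}
Let $m$ be large and divisible, and put $j = \varepsilon m$. We view the sections of $mN$ as rational functions and denote by $U \subset \OO_D$ the space of their restrictions to $S$. Let $U' \subseteq U$ consist of the functions that vanish to order at least $j$ along $D$. We bound $\dim U/U'$ and $\dim U'$ separately.

Choose a vector field $\partial$ on $X$ that is regular along $D$ and transversal to $D$. Extend it to a $\CC(T)$-derivation of $\CC(W)$. It commutes with restriction to $S$, and none of its poles on $W$ contains $Z$. Let $B$ be twice its divisor of poles plus $\sum G_i$. Then $Z \not\subseteq B$, and $\partial^i$ maps $H^0(W,mN)$ into $H^0(W, mN + iB)$. If $u \in U$ has order exactly $i$ along $D$, then $\partial^i u$ does not vanish on $D$. Filtering $U$ by the order along $D$, we get
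\begin{equation}\label{Eq.Low}
\dim U/U' \leq j \cdot h^0(W|Z, mN + jB) .
\end{equation}

Next, let $\mu \colon W' \to W$ resolve the base ideal of $|mN|$. We may assume that $\mu$ is an isomorphism over the generic point of $Z$ and that the strict transform $S'$ of $S$ is smooth. The moving part $M$ of $\mu^*|mN|$ is nef and big, and $S' \not\subseteq \BB_+(M)$. As $\beta$ is big, there is an ample $\QQ$-divisor $H_0$ such that $N - H_0$ is big for all $N$ close to $\beta$. Then $M - m\mu^*H_0$ is pseudo-effective. Moreover, $K_{W'} + S' \geq \mu^*\Xi$, and $H_0 + \varepsilon\Xi$ is ample for small $\varepsilon$. So $j(K_{W'} + S') + M$ is pseudo-effective, and (V4) applies.

Since $X$ and $D$ are smooth, the only possible pole of the $j$-canonical form $\omega^{j/r}$ on $S'$ is the strict transform of $D$, and its order is at most $j$. Multiplication by $\omega^{j/r}$ therefore embeds $U'$ into $H^0(S', jK_{S'} + M|_{S'})$. We extend these sections to $W'$ by (V4) and push them forward to $W$. This gives
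\begin{equation}\label{Eq.High}
\dim U' \leq h^0(W|S, mN + j\Xi) .
\end{equation}
Now add \eqref{Eq.Low} and \eqref{Eq.High}, multiply by $n!/m^n$, and let $m \to \infty$.
\end{proof}

Claims~\ref{Claim.Slope} and \ref{Claim.Count} yield $\delta \leq n \vol_{W|Z}(N + \varepsilon B)$. By (V3), the right-hand side tends to zero as $N \to \beta$ and $\varepsilon \to 0$. This is a contradiction.
\end{proof}

\section{The Lie algebra of a conic bundle}\label{Sec.Conic}

In this section we construct velocities and prove Theorem~\ref{Thm.Conic}. The point is that a single pole along a divisor produces all polar parts along it, see Proposition~\ref{Prop.Vertical}.

Let $F$ be a conic structure. We call a divisor over $X$ \emph{horizontal} if its valuation is trivial on $F$, and \emph{vertical} otherwise. The horizontal divisors are the closed points of $Q_F$. We put
\[
\fv_F = \Der_F(K), \qquad \fl_F = H^0(Q_F, T_{Q_F/F}) \subset \fv_F .
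\]

\begin{lemma}\label{Lem.Cayley}
We have $\fl_F \subseteq \fg(X)$, and every vertical divisor is polar.
\end{lemma}

\begin{proof}
The group $\Aut(Q_F)$ is the group of units of a quaternion algebra modulo scalars. Each $u \in \fl_F$ corresponds to a quaternion $\tilde u$ of trace zero. The quaternion $1 + t\tilde u$ defines an arc $g_u(t)$ with velocity $u$. If $D$ is vertical and $u \neq 0$, then $au \in \fl_F$ has a pole along $D$ for a suitable $a \in F$.
\end{proof}

Choose an $F$-basis $u_1, u_2, u_3$ of $\fl_F$, and let $u^1, u^2, u^3$ be the dual basis for the Killing form. We consider the $\CC$-linear operator $C = \sum_i \ad(u_i)\ad(u^i)$ on $\Der(K)$.

\begin{lemma}\label{Lem.Casimir}
The operator $C$ is a projection of $\Der(K)$ onto $\fv_F$. Moreover, for $\xi \in \Der(K)$, $b \in F$ and $u,v \in \fl_F$ we have
\begin{equation}\label{Eq.Identity}
[bu,[v,\xi]] - [u,[bv,\xi]] = \xi(b)\,[u,v] .
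\end{equation}
\end{lemma}

\begin{proof}
Over an algebraic closure $\bar F$, the conic is a line with coordinate $y$. The Casimir element is $-\frac14(ef + fe - 2h^2)$, where $e = \partial_y$, $h = y\partial_y$ and $f = y^2\partial_y$. A direct computation shows that it kills every function $a(y)$ and fixes every vector field $a(y)\partial_y$. So $C$ is the identity on $\fv_F$, and $(C\xi)(b) = \sum_i u_i u^i(\xi(b)) = 0$ for $b \in F$.

With $a = \xi(b)$, the left-hand side of \eqref{Eq.Identity} expands to $a[u,v] + u(a)v - v(a)u$. The last two terms cancel, since $u$ and $v$ are proportional over $K$.
\end{proof}

\begin{proposition}\label{Prop.Vertical}
An element of $\fv_F$ lies in $\fg(X)$ if all its horizontal poles are polar.
\end{proposition}

\begin{proof}
Let $P$ be a horizontal polar divisor.

\begin{claim}\label{Claim.Pole}
Some element of $\fg(X) \cap \fv_F$ has a pole at $P$.
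\end{claim}

\begin{proof}
Let $\xi \in \fg(X)$ have a pole at $P$. By \eqref{Eq.Identity} we have $\xi(b)\fl_F \subseteq \fg(X)$ for all $b \in F$. This settles the case where some $\xi(b)$ has a pole at $P$. Otherwise, $\xi|_F \colon F \to \OO_P$ extends to a derivation $\xi'$ of $\OO_P$, as $Q_F$ is smooth. Then $\xi - \xi' \in \fv_F$ has a pole at $P$, whereas $C\xi'$ has none. So $C\xi = C\xi' + (\xi - \xi')$ is the desired element.
\end{proof}

Let $\fw$ be the span of $[\fl_F, \fg(X) \cap \fv_F]$. Since $b[u,\eta] = [bu,\eta]$ for $b \in F$ and $\eta \in \fv_F$, this is an $F$-subspace. It is $\fl_F$-stable, and $\fl_F \subseteq \fw \subseteq \fg(X) \cap \fv_F$. Taking the bracket with an element of $\fl_F$ that does not vanish at $P$ increases the order of a pole at $P$. So $\fw$ has an element with a pole at $P$, by Claim~\ref{Claim.Pole}.

The module $(\fv_F/\fl_F) \otimes_F \bar F$ is the direct sum of the spaces of polar parts at the geometric points of $Q_F$. The summand at $y = 0$ has the basis $w_i = y^{-i}\partial_y$, $i \geq 1$. With $w_0 = 0$ we have
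\[
[e,w_i] = -i\,w_{i+1}, \qquad [h,w_i] = -(i+1)w_i, \qquad [f,w_i] = -(i+2)w_{i-1} .
\]
Hence the summands are simple. They are pairwise non-isomorphic, because a global vector field acts locally finitely on a summand exactly when it vanishes at the corresponding point. Thus $(\fw/\fl_F) \otimes_F \bar F$ is the sum of a Galois-stable set of summands. It therefore contains all polar parts at $P$. As this holds for every horizontal polar divisor, the proposition follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Thm.Conic}]
\eqref{C1}: Here $\fl_F$ is stable under $\Bir(X)$. Fix $z \in K \setminus F$. A vector field $\eta$ lies in $\fl_F$ if and only if $\eta(F) = 0$ and the Wronskian of $\eta(z), u_1(z), u_2(z), u_3(z)$ with respect to $u_1$ vanishes. So $\fl_F$ is an ideal of $\fg(X)$ by Lemma~\ref{Lem.Equations}. For $\xi \in \fs(X)$ we get $\xi = C\xi \in \fl_F$. Thus $\fs(X) = \fl_F$. This algebra is simple over $\CC$, since for every ideal $I$ the span of $[\fl_F, I]$ is an ideal over $F$.

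\eqref{C2}: Let $F \neq F'$ be conic structures. Both are algebraically closed in $K$ and have transcendence degree $n-1$, so there is $b \in F' \setminus F$. A pole of $b$ on $Q_F$ is vertical for $F'$, hence polar. By Lemma~\ref{Lem.Cayley}, $R = R_X$ is the union of the coordinate rings of the affine curves obtained by removing finitely many polar points from $Q_F$. It is therefore a Dedekind domain with fraction field $K$, and its non-zero primes are the non-polar divisors. Such divisors exist by Proposition~\ref{Prop.Uniruled}. Since $R$ is locally a localization of one of these coordinate rings, $\Der(R)$ is a finitely generated $R$-module.

Summing over all conic structures, Proposition~\ref{Prop.Vertical} gives
\[
\fs' \coloneqq \sum\nolimits_F \Der_F(R) \ \subseteq \ \fs(X) \ \subseteq \ \Der_{K_0}(R) .
\]

\begin{claim}
The $R$-modules $\fs'$ and $\Der_{K_0}(R)$ have the same rank.
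\end{claim}

\begin{proof}
Let $r$ be the rank of $\fs'$. We have to show that $K$ has transcendence degree at most $r$ over $K_0$. Consider products $\rho(t) = g_{v_1}(t_1) \cdots g_{v_k}(t_k)$ of arcs from Lemma~\ref{Lem.Cayley}, taken for arbitrary conic structures. The closure of $\{(x, \rho(t)x)\}$ in $X \times X$ is irreducible, contains the diagonal, and can only grow when a factor is added. Let $\Gamma$ be such a closure of maximal dimension, and let $\Gamma_x$ be its fibre over $x \in X$.

The partial derivatives of $t \mapsto \rho(t)x$ lie in the $\Bir(X)$-stable distribution $K\fs'$. Hence $\dim \Gamma_x \leq r$ for general $x$. By maximality, the rational map $x \mapsto \Gamma_x$ to the Hilbert scheme of a projective model of $X$ is invariant under every $g_v(t)$, for general $t$. Its coordinates are thus killed by all $\fl_F$, so they lie in $K_0$. Since $x \in \Gamma_x$, a general fibre of the rational map defined by $K_0$ lies in some $\Gamma_x$ of dimension at most $r$.
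\end{proof}

The support of $\Der_{K_0}(R)/\fs'$ is now a finite set of closed points of $Q_F$ that is stable under $\Aut(Q_F)$. Such a set is empty. Hence $\fs(X) = \Der_{K_0}(R)$.

No ideal of $R$ other than $0$ and $R$ is stable under $\fs(X)$, because a positive order of vanishing at a point of $Q_F$ is lowered by some element of $\fl_F$. By a theorem of Jordan \cite{Jor86}, a non-zero Lie algebra of derivations of a commutative $\QQ$-algebra $R$ is simple if it is an $R$-submodule of $\Der(R)$ and stabilizes no ideal other than $0$ and $R$. So $\fs(X)$ is simple.

\medskip

In both cases, $K_0$ is stable under $\Bir(X)$, and it is the common kernel of the $\fl_F$. By Lemma~\ref{Lem.Equations} it is $\fg(X)$-stable, so $\fs(X)$ is an ideal. If $\xi \in \Der(K)$ commutes with $\fl_F$, then $[bu,\xi] = -\xi(b)u$ shows that $\xi \in \fv_F$, and so $\xi = C\xi = 0$. Thus
\begin{equation}\label{Eq.Centralizer}
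\textrm{the centralizer of $\fs(X)$ in $\Der(K)$ is zero.}
\end{equation}
Consequently, every non-zero ideal of $\fg(X)$ meets $\fs(X)$ non-trivially, and hence contains it.
\end{proof}

\section{Velocities of Cremona transformations}\label{Sec.Cremona}

We now specialize to $X = \PP^n$. We first identify the polar hypersurfaces for arbitrary $n$, and then prove Theorem~\ref{Thm.Plane}.

An irreducible hypersurface is \emph{contractible} if a Cremona transformation maps it onto a variety of smaller dimension. A \emph{limit of contractible hypersurfaces} is a hypersurface $\{h|_{t=0} = 0\}$ obtained as follows: $(T,0)$ is a pointed smooth curve, and $h \in \OO_{T,0}[x_0, \ldots, x_n]$ is a form with non-zero reduction that defines a contractible hypersurface over the algebraic closure $L$ of $\CC(T)$.

\begin{proposition}\label{Prop.Pn}
The ring $R_n = R_{\PP^n}$ is a principal ideal domain. It is obtained from $\CC[x_1, \ldots, x_n]$ by inverting the equations of the polar hypersurfaces. The Lie algebra $\fg(\PP^n)$ is simple and equal to $\Der(R_n)$. An irreducible hypersurface $D$ is polar if and only if it is a component of a limit of contractible hypersurfaces.
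\end{proposition}

\begin{proof}
The fields $F_i = \CC(x_j \mid j \neq i)$ are conic structures with intersection $\CC$. By Theorem~\ref{Thm.Conic}, the algebra $\fg(\PP^n) = \fs(\PP^n) = \Der(R_n)$ is simple. A divisor over $\PP^n$ that is horizontal for all $F_i$ is a prime divisor of $\AA^n$. So every other divisor is polar. This gives the description of $R_n$, which is a localization of $F_n[x_n]$ and hence principal. It also shows that contractible hypersurfaces are polar.

Assume that $D$ is a component of $\{h|_{t=0} = 0\}$ with $h$ as above. We may assume that $D$ meets $\AA^n$, and we dehomogenize $h$. By the previous paragraph, applied over $L$, we have $h^{-1}\partial/\partial x_1 \in \fg(\PP^n_L)$. By Lemma~\ref{Lem.Limit}, $(h|_{t=0})^{-1}\partial/\partial x_1$ lies in $\fg(\PP^n)$. So $D$ is polar.

Conversely, let $\theta$ be an arc whose velocity has a pole along $D$. Write $\theta = (g_0 : \cdots : g_n)$ with coprime forms $g_i \in \OO_{T,0}[x_0, \ldots, x_n]$ of degree $d$. Then $g_i|_{t=0} = h_0 x_i$ for a non-zero form $h_0$. This form vanishes on $D$, as $\theta$ is undefined along $\{0\} \times D$. The Jacobian determinant $J$ of the $g_i$ reduces to $d\,h_0^{n+1}$. After a finite base change, $J$ is a product of geometrically irreducible forms over $\OO_{T,0}$. Each of them defines a hypersurface that is contracted by the generic member of $\theta$, and the reduction of one of them vanishes on $D$.
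\end{proof}

\begin{example}\label{Exa.Cubic}
Let $D = \{h = 0\} \subset \PP^4$ be a smooth cubic. We may assume that it contains the line $x_2 = x_3 = x_4 = 0$. A general plane through this line meets $D$ residually in a smooth conic. Hence $F = \CC(x_3/x_2, x_4/x_2, h/x_2^3)$ is a conic structure on $\PP^4$. The divisor $D$ is vertical for $F$, hence polar. Contractible hypersurfaces are ruled, and a ruled unirational threefold is rational. By \cite{CG72}, $D$ is therefore not contractible.
\end{example}

By an \emph{analytic family} we mean a family of Cremona transformations that is given, together with its inverse, by forms whose coefficients are holomorphic in $t$ near $0$.

\begin{proof}[Proof of Theorem~\ref{Thm.Plane}]
\eqref{P1}$\Rightarrow$\eqref{P2}: The forms $g$ and $g'$ that define the family and its inverse satisfy $g'(g) = h \cdot (x_0,x_1,x_2)$ with $h \neq 0$. This is a polynomial system in the coefficients of $g, g', h$. By \cite[Theorem~1.10]{Art69}, its solution can be approximated to any order by solutions in algebraic power series. A sufficiently close approximation is an arc with velocity $\xi$.

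\eqref{P2}$\Rightarrow$\eqref{P3}: By Theorem~\ref{Thm.Poles}, a polar curve $D$ is rational and has $\kappa(\PP^2,D) = -\infty$. By the theorem of Coolidge and Mohan Kumar--Murthy \cite{KM82}, such a curve is Cremona equivalent to a line.

\eqref{P4}$\Rightarrow$\eqref{P1}: Every conjugate of $\partial_y$ generates a rational action of the additive group. The composition of these actions, all at time $t$, is an algebraic family parametrized by $\AA^1$. Its derivative at $0$ is the sum of the generators.

\eqref{P3}$\Rightarrow$\eqref{P4}: Let $\fu$ be the set of finite sums of conjugates of $\partial_y$. It is a $\Bir(\PP^2)$-stable vector space, since $a\partial_y$ is conjugate to $\partial_y$ for every $a \in \CC(x)^*$. As $\mathfrak{sl}_2(\CC(x))$ is spanned by nilpotent elements, $\fu$ also contains $\CC(x)\,y\partial_y$.

\begin{claim}\label{Claim.Chart}
We have $\Der(\CC(x)[y]) \subseteq \fu$.
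\end{claim}

\begin{proof}
For polynomial vector fields this is the observation of Anders\'en and Lempert \cite{AL92}. Namely, for $e \geq 0$ the homogeneous fields of degree $e+1$ form the sum of two non-isomorphic simple $\mathrm{GL}_2$-modules, one of which is the kernel of the divergence. So they are generated by $x^{e+1}\partial_y$ and $x^e y\partial_y$. A monomial transformation turns $x^a y^b(\lambda x\partial_x + \mu y\partial_y)$, where $a,b \in \mathbb{Z}$, into a field of the same shape with $a \geq 0$ and $b = 0$. Hence $\fu$ contains all Laurent polynomial fields. Translations in $x$ and partial fractions give the claim.
\end{proof}

Call $F$ a \emph{ruling} if $F = \CC(x')$ and $K = \CC(x',y')$ for some $x', y'$. Let $\Sigma_F$ consist of the vertical divisors and of the $F$-rational points of $Q_F = \PP^1_F$. Call a set $\Sigma$ of divisors over $\PP^2$ \emph{good} if $\fu$ contains every vector field whose poles all lie in $\Sigma$.

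We expand the coefficients of $\partial_{x'}$ and $\partial_{y'}$ into partial fractions in $F(y')$. This writes any vector field $\eta$ as a sum of fields that have at most one horizontal pole each. This pole is either $y' = \infty$ or a pole of $\eta$. Every $F$-rational point can be moved to infinity, so Claim~\ref{Claim.Chart} shows that $\Sigma_F$ is good.

\begin{claim}\label{Claim.Glue}
Let $K = \CC(x',y')$, $F = \CC(x')$ and $F' = \CC(y')$. If $\Sigma$ is good and contains $\Sigma_F$, then $\Sigma \cup \Sigma_{F'}$ is good.
\end{claim}

\begin{proof}
A divisor that is vertical for $F'$ and horizontal for $F$ is of the form $y' = c$ with $c \in \PP^1(\CC)$. So all divisors that are vertical for $F'$ lie in both $\Sigma$ and $\Sigma_{F'}$. Expand a field with poles in $\Sigma \cup \Sigma_{F'}$ into partial fractions over $F'$. Each term has all its poles in $\Sigma$ or all its poles in $\Sigma_{F'}$.
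\end{proof}

By the Noether--Castelnuovo theorem, $\Bir(\PP^2)$ is generated by the stabilizer of $\CC(x)$ and the exchange of $x$ and $y$. Hence any two rulings are joined by a chain of pairs as in Claim~\ref{Claim.Glue}, and every finite union of sets $\Sigma_F$ is good.

Now let $\xi$ satisfy \eqref{P3}. Its poles that are not curves of $\AA^2$ are vertical for $\CC(x)$ or for $\CC(y)$. Each of its finitely many other poles is Cremona equivalent to a line, hence vertical for some ruling. So $\xi \in \fu$.
\end{proof}

Combining Theorem~\ref{Thm.Plane} with Proposition~\ref{Prop.Pn}, we get a statement about plane curves alone:

\begin{corollary}
Every component of a limit of contractible plane curves is Cremona equivalent to a line, whatever its multiplicity in the limit. \qed
\end{corollary}

\section{Isomorphisms of Lie algebras}\label{Sec.Iso}

In this section we recover a conic bundle from its Lie algebra. We use the following theorem of Skryabin \cite{Skr88}, in the form given in \cite[Theorem~1]{GP04}. For $i = 1,2$, let $A_i$ be a commutative $\CC$-algebra, and let $L_i \subseteq \Der(A_i)$ be a Lie subalgebra and $A_i$-submodule such that $L_i(A_i)$ spans $A_i$. Then every isomorphism $L_1 \to L_2$ is induced by an isomorphism between $A_1$ and $A_2$.

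\begin{proof}[Proof of Theorem~\ref{Thm.Iso}]
By Theorem~\ref{Thm.Conic}, an isomorphism $\Phi \colon \fg(X) \to \fg(X')$ maps $\fs(X)$ onto $\fs(X')$. The two cases of that theorem are distinguished by the identity
\[
[[u,v], \ad(u)^3 v] = 0 .
\]
It holds in $\fl_F$, where $\ad(u)^3 \in F \ad(u)$. In case \eqref{C2}, choose $v \in \Der_F(R_X)$ with a horizontal pole $P$, and $u \in \fl_F$ not vanishing at $P$. Then $[u,v]$ and $\ad(u)^3v$ are vector fields on a curve with different orders at $P$, so they do not commute. Thus $X$ and $X'$ fall into the same case.

In case \eqref{C1}, the field $F$ is the centroid of $\fl_F$, and $Q_F$ is the variety of Borel subalgebras of $\fl_F$. So $\Phi|_{\fs(X)}$ is induced by a birational map $\phi$. In case \eqref{C2}, the span of $\fs(X)(R_X)$ is a non-zero $\fs(X)$-stable ideal, hence equal to $R_X$. Skryabin's theorem again gives a birational map $\phi$ that induces $\Phi|_{\fs(X)}$. For $\xi \in \fg(X)$, the field $\Phi(\xi) - \phi_*\xi$ commutes with $\fs(X')$, so it vanishes by \eqref{Eq.Centralizer}.

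Finally, suppose that $g \in \Bir(X)$ acts trivially on $\fl_F$. It fixes $u$ and $bu$ for all $u \in \fl_F$ and $b \in F$, so it fixes $F$ pointwise. Then $g \in \Aut(Q_F)$, and this group acts faithfully on $\fl_F$. This proves uniqueness.
\end{proof}

Following \cite{RUvS}, a map $\Bir(X) \to \Bir(X')$ \emph{preserves algebraic families} if it transforms every algebraic family into one with the same parameter variety. For $X = X' = \PP^n$, the next statement follows from \cite{UZ21}.

\begin{corollary}
Assume that $X$ and $X'$ have conic structures. Let $\Psi \colon \Bir(X) \to \Bir(X')$ be a group isomorphism such that $\Psi$ and $\Psi^{-1}$ preserve algebraic families. Then $\Psi$ is the conjugation by a birational map $X \dashrightarrow X'$.
\end{corollary}

\begin{proof}
Let $T_m$ be the curve obtained from $(T,0)$ by replacing $\OO_{T,0}$ with $\CC + t^m\OO_{T,0}$. An arc descends to an algebraic family parametrized by $T_m$ if and only if it is the identity modulo $t^m$. So $\Psi$ preserves this property. If $\theta$ satisfies \eqref{Eq.Velocity}, we define $d\Psi(\xi)$ as the coefficient of $t^m$ in $\Psi(\theta)^*$.

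After a base change as in Proposition~\ref{Prop.Lie}, two arcs with the same velocity differ by an arc that is the identity modulo $t^{m+1}$. Hence $d\Psi$ is well defined. The formulas in the proof of that proposition show that it is an isomorphism of Lie algebras, with inverse $d(\Psi^{-1})$. By Theorem~\ref{Thm.Iso}, it is induced by a birational map $\phi$. As $d\Psi$ is equivariant for conjugation, $\Psi(g)$ and $\phi g \phi^{-1}$ act in the same way on $\fg(X')$. They are therefore equal.
\end{proof}

\end{document}
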